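\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{definitionalpha}[theoremalpha]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\OO{{\mathcal O}}
\def\LL{{\mathcal L}}
\def\bb{{\mathfrak b}}
\def\sP{{\mathsf P}}
\def\sQ{{\mathsf Q}}
\def\sR{{\mathsf R}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Undecidability of Zariski decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

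\begin{abstract}
We construct two big divisors $D_0,D_1$ on a smooth complex projective variety
such that no algorithm decides, given $a$ and $b$, whether $aD_0+bD_1$ has a
Zariski decomposition on some birational model.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this article is to show that the existence of a Zariski
decomposition for a big divisor cannot be decided by an algorithm. This remains
so when the variety is fixed and the divisor moves in the span of two given big
divisors.

Zariski \cite{Zariski} wrote every effective divisor $D$ on a smooth projective
surface as the sum of a nef $\Q$-divisor carrying all the sections of the
multiples of $D$, and an effective remainder. The two parts are found by linear
algebra. They reduce the study of the section ring
\[
R(X,D)=\bigoplus_{m\geq 0}H^0(X,mD)
\]
to the nef case. In higher dimensions one has to allow both blow-ups and, by an
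example of Cutkosky's \cite{Cutkosky}, irrational coefficients. This leads to
the following notion, due to Cutkosky, Kawamata \cite{Kawamata} and Moriwaki.

\begin{definitionalpha}
Let $D$ be a big divisor on a smooth projective variety $X$. A real (resp.\
rational) \emph{Zariski decomposition} of $D$ consists of a birational morphism
$\mu:Y\to X$ from a smooth projective variety and an equality $\mu^*D=P+N$ of
$\R$-divisors (resp.\ $\Q$-divisors), where $P$ is nef, $N$ is effective, and
$H^0(Y,\lfloor mP\rfloor)=H^0(Y,m\mu^*D)$ for all $m\geq1$.
\end{definitionalpha}

A rational decomposition exists whenever $R(X,D)$ is finitely generated, for
instance for a big canonical divisor \cite{BCHM}. On the other hand, Nakayama
\cite{Nakayama} found a big divisor on a fourfold with no real decomposition,
and Lesieutre \cite{Lesieutre} gave further counterexamples among
$\R$-divisors.

K\"uronya and Maclean \cite{KM} showed that a decomposition
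$\overline D=\mathbf P_D+\mathbf N_D$ always exists among b-divisors; for big
divisors see also Boucksom, Favre and Jonsson \cite{BFJ}. What is left of the
classical problem is to determine when $\mathbf N_D$ is pulled back from a
single model. The examples just quoted show that this can fail, but they leave
room for a criterion. We prove that no effective criterion exists.

A Turing machine is called \emph{mortal} if it halts from every configuration,
that is, from every state and every contents of its infinite tape. By a theorem
of Hooper's \cite{Hooper}, no algorithm decides whether a Turing machine is
mortal. Our main result is the following.

\begin{theoremalpha}\label{thm:main}
There exist a smooth complex projective variety $X$, big divisors $D_0,D_1$ on
$X$, and an algorithm which assigns to each Turing machine $T$ two positive
integers $a,b$, such that $D=aD_0+bD_1$ has the following properties.
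\begin{enumerate}
\item If $T$ is mortal, then $R(X,D)$ is finitely generated, and $D$ has a
rational Zariski decomposition with semiample positive part.
\item If $T$ is not mortal, then $D$ has no real Zariski decomposition.
\end{enumerate}
Hence it is undecidable, given $a$ and $b$, whether $aD_0+bD_1$ has a real
Zariski decomposition, whether it has a rational one, and whether its section
ring is finitely generated.
\end{theoremalpha}

Our $X$ has dimension $94$; we have not tried to lower this number. The stable
base loci of all the divisors concerned lie in a fixed union of copies of
$\PP^1$ and $\PP^1\times\PP^1$, which is contracted to a point by a small
birational morphism $\pi:X\to V$.

\begin{corollaryalpha}\label{cor:main}
With notation as above:
\begin{enumerate}
\item It is undecidable whether $\pi$ has a $D$-flip, that is, whether
$\bigoplus_m\pi_*\OO_X(mD)$ is a finitely generated $\OO_V$-algebra.
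\item There is no computable function $f$ such that $R(X,aD_0+bD_1)$ is
generated in degrees at most $f(a,b)$ whenever it is finitely generated.
\end{enumerate}
\end{corollaryalpha}

The proof rests on an exact formula for $\mathbf N_D$ on a large class of
varieties (Proposition~\ref{prop:formula}). As in Nakayama's example, the
obstruction to a Zariski decomposition is a convex set which is not a
polyhedron. In his case it comes from the round nef cone of an abelian surface.
Ours is cut out by the orbits of a system of affine maps, which we are able to
program.

Gluing toric charts with monodromy, and summing monomials over orbits, are
familiar from Mumford's degenerations \cite{Mumford} and Tsuchihashi's cusps
\cite{Tsuchihashi}. We use branched covers of such charts, which permits
monodromy with non-integral matrices. The coding of stacks by real numbers is
standard, and Hooper's theorem was applied to piecewise affine maps by Blondel,
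Bournez, Koiran, Papadimitriou and Tsitsiklis \cite{BBKPT}. Undecidable
problems about automorphisms and rational self-maps of a fixed variety were
found by Poonen (see \cite[\S12]{Poonen}) and Bell \cite{Bell}.

The paper is arranged as follows. Section~2 introduces our combinatorial model
and states the theorem which links it to geometry. Assuming that theorem, we
deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:main} in Section~3. Its
proof occupies Section~4.

\section{Strategy and overview.}

We work over $\C$. Let $D$ be a big divisor on a smooth projective variety $X$,
and let $\bb_m$ be the base ideal of $|mD|$. By \cite[\S3]{KM}, the coefficient
in $\mathbf N_D$ of a prime divisor $F$ over $X$ is
\[
\sigma_F(D)=\lim_{m\to\infty}\frac{\ord_F\bb_m}{m}=\inf_m\frac{\ord_F\bb_m}{m}\ .
\]
If $\mu^*D=P+N$ is a real Zariski decomposition, then
\begin{equation}\label{eq:sigmaN}
\sigma_F(D)=\ord_FN\qquad\text{for all }F.
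\end{equation}
Indeed, every member of $|m\mu^*D|$ contains $mN$, and the asymptotic orders of
the nef and big divisor $P$ vanish \cite[III.1]{Nakayama}.

Vectors are ordered coordinatewise, and ``minimal'' refers to this order. We
write $|x|=\sum|x_k|$ and $\R_+=[0,\infty)$.

Consider the zero section of $\bigoplus\OO(-a_k)$ over $\PP^1$ and a line
bundle of degree $\delta$ on it. A monomial section of degrees $i_k$ in the
fibre coordinates, which vanishes to order $x$ at one pole, vanishes to order
$x'=\delta+\sum a_ki_k-x$ at the other. If several such curves are plumbed
together along a graph, a monomial is transported along every path. One expects
it to occur in a section only if no exponent ever becomes negative. The next
definition is a weighted form of this situation.

\begin{definition}
A \emph{network} of dimension $n$ is a finite connected graph without loops,
together with the following data for each edge $e$ with ends $p,q$: a
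\emph{block} $J_e\subset\{1,\dots,n\}$ with $0<|J_e|<n/2$, positive integers
$\alpha_{e,p},\alpha_{e,q}$, and integers $a_{e,k}$ for $k\notin J_e$. We
require that
\begin{enumerate}
\item[(N1)] distinct edges with a common vertex have disjoint blocks;
\item[(N2)] $a_{\min}\geq10\alpha$, where $a_{\min}=\min a_{e,k}$ and
$\alpha=\max\alpha_{e,p}$;
\item[(N3)] there are positive integers $n_p$ with
$n_p/\alpha_{e,p}^{|J_e|}=n_q/\alpha_{e,q}^{|J_e|}$ for every edge.
\end{enumerate}
A \emph{degree} is a collection $\delta=(\delta_{e,j})_{j\in J_e}$ of rational
numbers.
\end{definition}

Fix a degree. A \emph{state} of the edge $e$ is a real vector $y=(i,x,x')$,
where $i=(i_k)_{k\notin J_e}$ and $x,x'\in\R^{J_e}$, such that
\begin{equation}\label{eq:edge}
\alpha_{e,p}\,x_j+\alpha_{e,q}\,x'_j=\delta_{e,j}+\sum_{k\notin J_e}a_{e,k}\,i_k
\qquad(j\in J_e).
\end{equation}
Each of the vectors $y_p=(i,x)$ and $y_q=(i,x')$ of $\R^n$ determines $y$, so
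we can \emph{transport} vectors across $e$ by an affine bijection. A vector at
$p$, or a state of $e$, thus determines a vector at each vertex and a state at
each edge of the universal covering tree, rooted at $p$ or $e$. We call this
collection its \emph{orbit}. The difference of two orbits is an orbit for the
degree $0$.

A vector or state is \emph{admissible} if its whole orbit is non-negative. The
admissible ones form closed convex sets $\Delta_p$ and $\Delta_e$. Paths will
always be without backtracking, and a \emph{ray} is a one-sided infinite path.

\begin{definition}
The degree $\delta$ is \emph{transient} if no admissible vector has an orbit
which is bounded along a ray. It is \emph{wild} if, for some $p$, there are
$x_1,x_2,\ldots\in\Delta_p$ and two-sided infinite paths
$\gamma_1,\gamma_2,\dots$ through the root such that the orbit of $x_i$ is
bounded along $\gamma_j$ if and only if $i=j$.
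\end{definition}

Both properties are unchanged when $\delta$ is multiplied by a positive
rational number. Here is the link with geometry.

\begin{theorem}\label{thm:network}
Let $\delta^0,\delta^1$ be integral degrees on a network of dimension $n$.
There are a smooth projective $n$-fold $X$, big divisors $D_0,D_1$ on $X$, and
a birational morphism $\pi:X\to V$ onto a normal projective variety with the
following properties. The morphism $\pi$ contracts a union of copies of the
varieties $(\PP^1)^{J_e}$ to a point, and is an isomorphism elsewhere. For
positive integers $a,b$, put $D=aD_0+bD_1$ and $\delta=a\delta^0+b\delta^1$.
\begin{enumerate}
\item If $\delta$ is transient, then $R(X,D)$ and $\bigoplus\pi_*\OO_X(mD)$ are
finitely generated, and $D$ has a rational Zariski decomposition with semiample
positive part.
\item If $\delta$ is wild, then neither algebra is finitely generated, and $D$
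has no real Zariski decomposition.
\end{enumerate}
\end{theorem}

The proof is postponed to Section~4. We will use the following consequence of
(N2) throughout. Call $x\in\R^n$ \emph{light} for $e$ if $x\geq0$ and
$\sum_{j\in J_e}x_j\leq|x|/2$. Such vectors form a convex cone. By (N1), a
non-negative vector which is not light for one edge at a vertex is light for
all the others. Put
\[
C_\delta=4\max|\delta_{e,j}|/a_{\min}\ ,
\]
and note that $C_0=0$.

\begin{lemma}\label{lem:growth}
Suppose that $x$ is light for $e$ and $|x|\geq C_\delta$. Then its transport
$x^*$ across $e$ is non-negative, satisfies $|x^*|\geq2|x|$, and is light for
every other edge at the far end of $e$. Consequently, along any path starting
with $e$, the orbit stays non-negative and its norm at least doubles at each
step.
\end{lemma}

\begin{proof}
Let $S=\sum_{k\notin J_e}x_k\geq|x|/2$. For $j\in J_e$ we have $x_j\leq S$ and
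$|\delta_{e,j}|\leq a_{\min}S/2$. So \eqref{eq:edge} gives
$x^*_j\geq(a_{\min}/2-\alpha)S/\alpha\geq4S\geq2|x|$. The other coordinates do
not change, and the assertions follow.
\end{proof}

Thus an orbit which has started to grow imposes no further conditions. We will
build a network in which an orbit can stay bounded only by following a
computation, and starts to grow on every path which departs from that
computation.

\section{Construction of the pencil of divisors}

We first replace Turing machines by one fixed system of affine rules depending
on a single rational parameter. We then turn this system into a network.

A \emph{register system} has finitely many real variables, called registers,
and finitely many \emph{rules}. A rule is a finite list of instructions
$z\leftarrow\mu z+\nu$, each acting on one register $z$. A \emph{run} is a
sequence of rules together with values of the registers before and after each
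instruction, changing as prescribed. It is \emph{$\beta$-bounded} if all these
values lie in $[-\beta,\beta]$. By compactness, if there are arbitrarily long
$\beta$-bounded runs, then there is a two-sided infinite one.

Put $B=400$, and let a \emph{digit} be a multiple of $4$ in $[0,B/2]$. To
\emph{push} the digit $d$ is to execute $z\leftarrow(z+d)/B$, and to \emph{pop}
it is to execute $z\leftarrow Bz-d$. In a sequence of these operations on one
register, match pops with earlier pushes as one matches brackets. The sequence
is \emph{legal} if matched operations carry the same digit.

A $1.05$-bounded sequence is legal. Indeed, by induction the operations between
a matched pair with digits $d,d'$ compose to the identity, so the pair changes
$z$ by $d-d'$, and $|d-d'|\leq2.1$ forces $d=d'$. Conversely, a legal sequence
can be executed with values in $[0,0.95]$: start from $\sum d_iB^{-i}$, where
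$d_1,d_2,\dots$ are the digits of the unmatched pops.

\begin{proposition}\label{prop:registers}
There is a register system with $5$ registers and $40$ rules, in which the
multipliers $\mu\in\{B^{-1},1,B\}$ are fixed and the constants $\nu$ are affine
functions over $\Q$ of a parameter $c$, with the following property. From a
Turing machine $T$ one can compute a value $c\in\Q\cap(0,1)$ such that:
\begin{enumerate}
\item if $T$ is mortal, there is no infinite $1.05$-bounded run;
\item otherwise there are infinitely many two-sided infinite $0.95$-bounded
runs whose sequences $(\tau_0,\tau_1,\dots)$ of future rules are distinct.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $T$ has at least one transition. Code its states and symbols
by distinct words of equal length in the digits $0$ and $4$. We store a
configuration in two stacks. The left one holds the tape to the left of the
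head. The right one holds the state, the scanned symbol and the rest of the
tape. There are eight \emph{commands}, namely pushing or popping $0$ or $4$ on
either stack; we name them by the digits $4,8,\dots,32$.

A transition moving right is carried out by popping the old state and symbol
from the right stack, pushing the new symbol on the left, and pushing the new
state on the right. A transition moving left gives one list of commands for
each symbol $s$: pop the old state and symbol from the right, pop $s$ from the
left, and push the new symbol, $s$ and the new state on the right. We obtain
non-empty words $w_1,\dots,w_r$ in the commands. The machine fails to be mortal
exactly when some infinite concatenation of these words is legal on both
stacks; the unmatched pops describe the visited part of the initial
configuration.

Let $\ell$ be the length of $w_10w_20\cdots w_r0$, and put
\[
W=W_1\cdots W_{2\ell}=0^\ell w_10w_20\cdots w_r0,\qquad c=\sum_i W_iB^{-i}\ .
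\]
Then $0<c<B^{-\ell}$, so $c<0.05$ and $1.5/c>2\ell$.

The registers are the two stacks, a control register, a program register $z$,
and a counter $t$. We name five digits \textsc{load}, \textsc{skip},
\textsc{begin}, \textsc{exec}, \textsc{flush}. Each rule pops one of them from
the control register, pushes another, and then acts as in the table. Here
$d\in\{0,4,\dots,32\}$, and ``read $d$'' means: pop $d$ from $z$, and execute
$t\leftarrow t-c$.
\begin{center}
\begin{tabular}{lll}
pop & push & action\\ \hline
\textsc{load}&\textsc{load}& push $0$ on $z$;\ $t\leftarrow t+c$\\
\textsc{load}&\textsc{skip}& $t\leftarrow t-1.8$;\ $t\leftarrow t+1.8$;\ $z\leftarrow z+c$\\
\textsc{skip}&\textsc{skip}& read $d$\\
\textsc{skip}&\textsc{begin}& read $0$\\
\textsc{begin} or \textsc{exec}&\textsc{exec}& read $d\neq0$; execute the command $d$\\
\textsc{exec}&\textsc{flush}& read $0$\\
\textsc{flush}&\textsc{flush}& read $d$\\
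\textsc{flush}&\textsc{load}& $t\leftarrow t+1.8$;\ $t\leftarrow t-1.8$
\end{tabular}
\end{center}
We take two copies of the last rule, which makes $40$ rules in all. They depend
on $T$ only through $c$.

Consider an infinite $1.05$-bounded run. By legality, each rule pops the
control digit pushed by its predecessor. Since $t$ is bounded, the last rule
occurs infinitely often. After discarding an initial segment, we use its
occurrences to divide the run into rounds. We have $t\leq-0.75$ between rounds,
and $t\geq0.75$ on leaving \textsc{load}. So each round pushes more than
$2\ell$ zeros on $z$, and then reads more than $2\ell$ digits.

Adding $c$ to $z$ has the same effect as pushing $W_{2\ell},\dots,W_1$ instead
of the last $2\ell$ zeros. After this substitution $z$ undergoes a
$1.05$-bounded, hence legal, sequence of pushes and pops. The number of pushes
minus the number of pops differs from $t/c$ by a constant, so only finitely
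many pops are unmatched. Each round reads the whole of its own copy of $W$.
Therefore every late round reads $W$ followed by zeros, and executes exactly
one of the words $w_i$. The resulting concatenation is legal on both stacks, so
$T$ is not mortal. This proves (1).

Conversely, take a legal infinite concatenation. Start with $t=-0.9$ and $z=0$.
Let each round push and read $\lceil1.8/c\rceil$ digits and execute the next
word of the concatenation. With suitable initial values of the other registers
this run is $0.95$-bounded. Hence there is a two-sided infinite $0.95$-bounded
run. It uses the last rule infinitely often in the future, and each time we may
choose either copy. This proves (2).
\end{proof}

We make two changes to this system. First, number the rules $\tau=1,\dots,40$,
add two registers $z_+,z_-$, and append to rule $\tau$ the instructions ``pop
$4\tau$ from $z_+$; push $4\tau$ on $z_-$''. A two-sided run of the old system
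extends to the new one by setting $z_+=\sum_{i\geq0}4\tau_iB^{-i-1}$ and
$z_-=\sum_{i\geq1}4\tau_{-i}B^{-i}$ at time $0$. Put $\kappa_\tau=4\tau/B$. In
any $1.05$-bounded execution of rule $\tau$,
\begin{equation}\label{eq:select}
|z_+-\kappa_\tau|\leq\frac{1.05}{B}\ \text{ at the start},\qquad
|z_--\kappa_\tau|\leq\frac{1.05}{B}\ \text{ at the end}.
\end{equation}
Secondly, split each instruction $z\leftarrow\mu z+\nu$ into $z\leftarrow-z$
and $z\leftarrow-\mu z+\nu$. Proposition~\ref{prop:registers} remains valid.
There are now seven registers $z_1,\dots,z_7$, and every instruction has the
form $z_i\leftarrow-\mu z_i+\nu$ with $\mu\in\{B^{-1},1,B\}$.

We can now define the network. Divide $n=94$ coordinates into $87$ groups:
seven pairs $\sR_1,\dots,\sR_7$, and singletons $\sP_\tau,\sQ_\tau$ for
$1\leq\tau\leq40$. For a group $G$ let $1+u_G$ be the mean of its coordinates,
and write the two coordinates in $\sR_i$ as
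\[
1+u_{\sR_i}\pm z_i\ .
\]
The graph consists of $40$ oriented cycles having one vertex $o$ in common.
Each edge has a label $(G;H)$, where the group $G$ is its block, and the group
$H$ is called its \emph{pivot}. The edges of cycle $\tau$ are, in order,
\[
(\sP_\tau;\sQ_1),\ (\sQ_1;\sP_\tau),\quad\dots,\ (\sR_i;\sQ_1),\ (\sQ_1;\sR_i),\
\dots,\quad(\sP_1;\sQ_\tau),\ (\sQ_\tau;\sP_1).
\]
In the middle there is one pair $(\sR_i;\sQ_1),(\sQ_1;\sR_i)$ for each
instruction $z_i\leftarrow-\mu z_i+\nu$ of rule $\tau$. On the two edges of
this pair we set $\mu_e=\mu$ and $\mu_e=\mu^{-2}$ respectively. On all other
edges $\mu_e=1$.

Put $\eta=B^{-2}/2$ and $\epsilon=\eta/4$. For an edge $e$ labelled $(G;H)$,
set
\[
\ell_e=u_H+\eta\sum_{G'\neq G}u_{G'}+\epsilon\psi_e\ .
\]
Here $\psi_e=\kappa_\tau^2-2\kappa_\tau z_+$ on the first edge of cycle $\tau$,
$\psi_e=\kappa_\tau^2-2\kappa_\tau z_-$ on its last edge, and $\psi_e=0$
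otherwise. The affine function $\ell_e$ involves only the coordinates outside
$G$. Each of them has coefficient at least $\eta/4$, and the constant term is
at least $-2$. Transport in the direction of $e$ is defined by
\begin{equation}\label{eq:transport}
u_G'=-\mu_eu_G+A\ell_e,\qquad\text{and}\qquad z_i'=-\mu_ez_i+\nu\ \text{ if }G=\sR_i,
\end{equation}
where $A$ is a large and divisible integer, independent of $c$.

In the original coordinates this reads
$\mu_ex_j+x'_j=1+\mu_e\pm\nu+A\ell_e$, with $\nu=0$ for singletons. Write
$\mu_e=\alpha_{e,p}/\alpha_{e,q}$ in lowest terms, $p$ being the source of $e$,
and multiply by $\alpha_{e,q}$. We obtain \eqref{eq:edge}, with integers
$a_{e,k}\geq A\eta/4$ independent of $c$, and with a degree $\delta(c)$ which
is affine in $c$. Condition (N1) is clear, and (N2) holds for large $A$. For
(N3), take $n_p=B^2\mu^{-2}$ at the middle vertex of the pair belonging to an
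instruction, and $n_p=B^2$ elsewhere. Since $\delta(c)=O(A)$, we have
$C_{\delta(c)}\leq C$ for a constant $C$ independent of $A$ and of $c\in[0,1]$.

\begin{proposition}\label{prop:simulation}
If $A$ is large enough, the following holds for every $T$, with $c$ as in
Proposition~\ref{prop:registers}. The degree $\delta(c)$ is transient if $T$ is
mortal, and wild otherwise.
\end{proposition}

\begin{proof}
Suppose that a non-negative orbit is bounded along a ray. We show that $T$ is
not mortal. Let $M$ be the upper limit of the largest coordinate along the ray.
On all late edges, \eqref{eq:transport} gives $\ell_e\leq(1+B^2)M/A$. At each
vertex, every coordinate lies outside the block of one of the two adjacent
edges of the ray. Hence
\[
\eta M/4-2\leq(1+B^2)M/A\ .
\]
For large $A$ this yields $M\leq16/\eta$, and then $\ell_e\leq0.01$ on all late
edges. As every $u_G$ is at least $-1$, on a late edge labelled $(\sQ_1;\sR_i)$
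we get $u_{\sR_i}\leq0.01+86\eta<0.05$. Both coordinates in $\sR_i$ are
non-negative, so $|z_i|\leq1.05$. Thus the output of every instruction met late
on the ray is bounded by $1.05$. So is its input, because of the way in which
the instructions were split.

After an initial segment, the ray runs through whole cycles, each of them
forwards or backwards. At a change of direction it passes through $o$ using the
first edges of two different cycles, or the last edges of two different cycles.
By \eqref{eq:select} this cannot happen late on the ray. Reading the ray in one
direction or the other, we therefore obtain arbitrarily long $1.05$-bounded
runs, in which unused registers are set to $0$. By
Proposition~\ref{prop:registers}, $T$ is not mortal.

Now suppose that $T$ is not mortal. Take a two-sided infinite $0.95$-bounded
run, and let $\gamma$ be the path through the corresponding cycles. The run
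prescribes the $z_i$ along $\gamma$, and we must find the $u_G$. The edges with
block $G$ cut $\gamma$ into intervals on which $u_G$ is to be constant, so we
have one unknown for each group and each such interval. To an edge with pivot
$H$ we attach the unknown $u_H$ of the interval containing it. This edge is the
last of its interval if $H$ is one of the $\sQ_\tau$, and the first otherwise.
Hence different edges receive different unknowns. Set all the remaining
unknowns to $0$, and write the first equation of \eqref{eq:transport} as
\[
u_H=\frac{u_G'+\mu_eu_G}{A}-\eta\sum_{G'\neq G}u_{G'}-\epsilon\psi_e\ .
\]
For large $A$ the right-hand side is a contraction of ratio at most $1/2$ in
the supremum norm. As $|\psi_e|\leq1$, there is a solution with all
$|u_G|\leq2\epsilon$. This gives an orbit whose coordinates along $\gamma$ lie
in $[0,2]$.

A path can leave $\gamma$ only at a vertex above $o$. Suppose that $\gamma$
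continues there by the first edge $e$ of cycle $\tau$, and let $e'$ be the
first edge of another cycle $\tau'$. By \eqref{eq:select},
\[
\psi_{e'}-\psi_e=(z_+-\kappa_{\tau'})^2-(z_+-\kappa_\tau)^2\geq7B^{-2}.
\]
The two edges have the same pivot, so
$\ell_{e'}-\ell_e\geq7\epsilon B^{-2}-4\eta\epsilon=5\epsilon B^{-2}$. Moreover
$|A\ell_e|\leq4\epsilon$. Crossing $e'$ therefore changes one coordinate to a
number which is at least $5\epsilon B^{-2}A$, while the others stay in $[0,2]$.
For large $A$ the new vector has norm at least $C$ and is not light for $e'$.
By Lemma~\ref{lem:growth}, the orbit is non-negative beyond $e'$ and tends to
infinity along every ray through $e'$. The same argument, with $z_-$ in place
of $z_+$, applies to the last edges of the cycles.

So the orbit is non-negative, and it is unbounded along every ray which leaves
$\gamma$. Applying this to the infinitely many runs of
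Proposition~\ref{prop:registers}(2), we see that $\delta(c)$ is wild.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $A$ as above, and choose $m>0$ such that $\delta^0=m\delta(0)$ and
$\delta^1=m\delta(1)$ are integral. Let $X,D_0,D_1,\pi$ be given by
Theorem~\ref{thm:network}. None of these depends on $T$. Given $T$, compute $c$
and write $c=b/(a+b)$. Then $a\delta^0+b\delta^1=m(a+b)\delta(c)$, and we
conclude by Proposition~\ref{prop:simulation}, Theorem~\ref{thm:network} and
Hooper's theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (1) follows in the same way. For (2), note that $X,D_0,D_1$ are defined
over a finitely generated field, over which one can compute the graded pieces
of $R(X,D)$ and their products. If $f$ existed, we could detect that $T$ is not
mortal by searching for a degree greater than $f(a,b)$ in which a new generator
is needed. Mortality can be detected as well, since by compactness it means
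that for some $N$ no configuration survives $N$ steps. Running both searches
would contradict Hooper's theorem.
\end{proof}

\section{The variety attached to a network.}

It remains to prove Theorem~\ref{thm:network}. We begin by constructing a
neighbourhood of the exceptional locus.

Let $e$ be an edge with ends $p,q$ and block $J$. Choose binary forms $f_p,f_q$
of degrees $\alpha_{e,p},\alpha_{e,q}$ whose product has simple roots. Put
\[
M_e=\big((\C^2\setminus0)^J\times\C^{\,n-|J|}\big)/(\C^*)^J ,
\]
with coordinates $T_j\in\C^2$ for $j\in J$ and $\xi_k$ for $k\notin J$. The
$j$-th factor $\C^*$ acts with weight $1$ on $T_j$ and with weight $-a_{e,k}$
on $\xi_k$. Thus $M_e$ is the total space of
$\bigoplus_k\OO(-a_{e,k},\dots,-a_{e,k})$ over $Z_e=(\PP^1)^J$. For an integral
degree $\delta$, let $\LL_\delta$ be the line bundle whose sections are the
functions of weight $(\delta_{e,j})_j$. Set $\xi_j=f_p(T_j)$ and
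$\xi_j'=f_q(T_j)$. Equation \eqref{eq:edge} says precisely that, for a
non-negative integral state $y=(i,x,x')$, the monomial
\[
\xi^y=\prod_{k\notin J}\xi_k^{i_k}\prod_{j\in J}\xi_j^{x_j}(\xi_j')^{x_j'}
\]
is a section of $\LL_\delta$.

A \emph{corner} is a point of $Z_e$ at which, for each $j$, one of
$\xi_j,\xi'_j$ vanishes. Its \emph{type} $\theta$ records which ones do. At
each corner choose a representative for which the non-vanishing $\xi_j,\xi'_j$
are equal to $1$. The slice on which they remain equal to $1$ is a chart of
$M_e$, with the $n$ vanishing $\xi$'s as coordinates, and it trivialises every
$\LL_\delta$. We write $y_\theta\in\R^n$ for the exponents of these coordinates
in $\xi^y$. There are $\alpha_{e,p}^{|J|}$ corners at which all the $\xi_j$
vanish; we call them $p$-corners. In the chart at a $p$-corner, $\xi^y$ is
exactly the monomial with exponent $y_p$. The same holds for $q$.

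Multiply the $n_p$ by a common factor so that the numbers
$n_p/\alpha_{e,p}^{|J_e|}$ are integers, and take this many copies of $M_e$.
For each vertex $p$ take $n_p$ small polydiscs in $\C^n$, whose centres we call
\emph{nodes} of type $p$. For each edge $e$ at $p$, choose a bijection between
these nodes and the $p$-corners on all the copies of $Z_e$; this is possible at
both ends of $e$ by (N3). Using the charts above, glue a thin tubular
neighbourhood of each copy of $Z_e$ to the polydiscs at its $p$-corners and
$q$-corners. By (N1), the copies through a node are coordinate subspaces
meeting only there, so thin tubes leave the polydisc through disjoint parts of
its boundary.

We obtain a complex manifold $M$ containing the compact union $Z$ of the copies
of the $Z_e$. The $\LL_\delta$ glue to line bundles on $M$, additively in
$\delta$. Passing to a connected component, we assume that $Z$ is connected. It
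has codimension at least $2$. Let $I$ be its ideal, and let $I_S$ be the ideal
of a component $S$.

\begin{lemma}\label{lem:algebraic}
A neighbourhood of $Z$ in $M$ is isomorphic to an open subset of a smooth
projective variety $X$, on which $Z$ is contracted to a point by a birational
morphism $\pi:X\to V$ as in Theorem~\ref{thm:network}. There are big divisors
$D_0,D_1$ on $X$ with $\OO_X(D_i)\cong\LL_{\delta^i}$ near $Z$. For each
$D=aD_0+bD_1$ there is a positive integer $\rho$ such that, for all large $m$,
\begin{equation}\label{eq:serre}
H^1(X,\OO_X(mD)\otimes I^{m\rho})=0\qquad\text{and}\qquad I^{m\rho}\subset\bb_m\ .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the bundle $\LL_\delta$ with all $\delta_{e,j}=1$. It is
ample on $Z$. Near a node of type $p$, the ideal $I$ is generated by the
coordinates lying in no block at $p$ and by the products of two coordinates
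from different blocks at $p$. So for a copy $S$ of $Z_e$, the map
\[
I|_S\longrightarrow I_S/I_S^2=\bigoplus_k\OO_S(a_{e,k},\dots,a_{e,k})
\]
has kernel of finite support, and its image is
$\bigoplus_k\mathfrak m_k(a_{e,k},\dots,a_{e,k})$. Here $\mathfrak m_k$ is the
ideal of the $p$-corners, of the $q$-corners, of both, or of the empty set.
These ideals are generated by forms of degree at most $2\alpha$ in each $T_j$.
By (N2), $I|_S\otimes\mathcal H^{-1}$ is globally generated. Hence $I/I^2$ is
ample on $Z$. By Grauert's criterion \cite[\S3, Satz 8]{Grauert}, this implies
that there is a contraction $\pi:M\to M_0$ of $Z$ to a normal point $0$.

We now use two algebraisation theorems. A complete local $\C$-algebra with an
isolated normal singularity is the completion of a local ring of a variety
\cite[Theorem 3.8]{Artin69}. A finite module over such a completion, locally
free off the closed point, comes from the henselisation
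\cite[Th\'eor\`eme 3]{Elkik}. Moreover, analytic germs, or coherent sheaves on
them, are isomorphic if their completions are \cite{Artin68}. We apply this to
$(M_0,0)$, to the sheaves $\mathcal F_i=\pi_*\LL_{\delta^i}$, and to the direct
image $\mathcal F$ of a relatively very ample power of $\mathcal H$. We find
that $(M_0,0)$ is the germ of a variety $V$ on which these three sheaves are
algebraic. After shrinking, compactifying and resolving away from $0$, we may
assume that $V$ is projective, and that off $0$ it is smooth and the sheaves
are invertible.

Let $X$ be the closure of $V\setminus0$ in $\PP(\mathcal F)$. Over a
neighbourhood of $0$ it is isomorphic to $M$, so it is smooth. The line bundle
$L_i=(\pi^*\mathcal F_i)^{\vee\vee}$ agrees with $\LL_{\delta^i}$ near $Z$,
since it does so outside a set of codimension at least $2$.

Let $\beta$ be the blow-up of $I$, with exceptional Cartier divisor $E$. As
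$I/I^2$ is ample, $-E$ is ample over $V$. Choose $H$ on $V$ with
$\beta^*\pi^*H-E$ ample. For large $\rho_0$ the divisors
$D_i=L_i+\rho_0\pi^*H$ are such that $\beta^*D_i-\rho_0E$ is ample. In
particular they are big. With $\rho=(a+b)\rho_0$, Serre vanishing on the
blow-up and Castelnuovo--Mumford regularity give \eqref{eq:serre}.
\end{proof}

From now on we fix $D$ and the corresponding degree $\delta$. Let $F$ be a
prime divisor over $X$ whose centre lies on a copy of $Z_e$. For a state
$y=(i,x,x')$ of $e$, put
\[
F(y)=\sum_{k\notin J_e}i_k\ord_F\xi_k+\sum_{j\in J_e}(x_j\ord_F\xi_j+x'_j\ord_F\xi'_j).
\]
The b-divisor $\mathbf N_D$ is given by the following formula.

\begin{proposition}\label{prop:formula}
We have $\sigma_F(D)=\inf_{y\in\Delta_e}F(y)$. Moreover
$\ord_Fs\geq m\,\sigma_F(D)$ for every holomorphic section $s$ of $mD$ defined
near $Z$.
\end{proposition}

We prove the two inequalities separately. Call an admissible vector or state
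\emph{escaping} if, for each $R$, its orbit has norm at most $R$ at only
finitely many vertices of the tree.

\begin{lemma}\label{lem:upper}
If $y\in\Delta_e$ is rational and escaping, there is an $m>0$ such that
$\ord_F\bb_m\leq mF(y)$ for all $F$ centred on a copy of $Z_e$. Furthermore,
$\sigma_F(D)\leq F(y)$ for every $y\in\Delta_e$.
\end{lemma}

\begin{proof}
By \eqref{eq:edge}, the non-negative states with $|i|<\rho$ form a bounded set.
So there is a finite subtree $\mathcal T$ which contains the root edge and
every edge whose state has $|i|<\rho$. Choose a large $k$ clearing the
denominators of the orbit on $\mathcal T$, and let $l\geq1$. We define local
sections of $lkD$ as follows.
\begin{itemize}
\item Near each node of type $p$, take $\sum\xi^{lkx}$, where $x$ runs over the
vectors at the vertices of $\mathcal T$ above $p$.
\item Along each copy $S$ of each $Z_{e'}$, away from the nodes, take
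$\sum\xi^{lky'}$, where $y'$ runs over the states at the edges of $\mathcal T$
above $e'$.
\end{itemize}
On an overlap, the two sums differ by the monomials of those vertices whose
edge above $e'$ is not in $\mathcal T$. These lie in $I_S^{lk\rho}$, which
equals $I^{lk\rho}$ there. So the sums define a section of $\OO_X(lkD)$ modulo
$I^{lk\rho}$. By \eqref{eq:serre} it lifts to $X$, and each of the local sums
lies in $\bb_{lk}$.

Near a general point of the centre of $F$, our sums are the power sums $p_l$ of
a fixed list of monomials, one of which is $\xi^{ky}$. Its length is at most
the number $N$ of vertices of $\mathcal T$. By Newton's identities,
\[
kF(y)\geq\min_{1\leq l\leq N}\frac{\ord_Fp_l}{l}\geq\frac{\ord_F\bb_{N!\,k}}{N!}\ .
\]
This proves the first assertion.

For the second it suffices to see that rational escaping vectors are dense in
$\Delta_p$. Since $|J_{e'}|<n/2$, every vector $v$ in an open cone around
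$(1,\dots,1)$ is light for all edges $e'$. If $x\in\Delta_p$, then
Lemma~\ref{lem:growth} for the degree $0$ shows that $x+v$ is admissible and
escaping.
\end{proof}

Now let $s\neq0$ be a section of $mD$ near $Z$. Its Newton polyhedron at a
corner is the convex hull of the exponents of its Taylor series, plus $\R^n_+$.
For a type $\theta$ of corners of $Z_e$, let $\Omega_\theta$ be $1/m$ times the
Minkowski average of these polyhedra, taken over all corners of type $\theta$
on all copies of $Z_e$.

\begin{lemma}\label{lem:lower}
$\Omega_\theta\subset\{y_\theta:y\in\Delta_e\}+\R^n_+$.
\end{lemma}

\begin{proof}
We first find, for each $e$, a polytope $\Pi_e$ of non-negative states such
that
\begin{equation}\label{eq:Pi}
\Omega_\theta=\{y_\theta:y\in\Pi_e\}+\R_+^n\qquad\text{for all types }\theta.
\end{equation}
Expand $s$ along one copy of $Z_e$ as an element of $\C[T_j][[\xi_k]]$. This
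ring is free of rank $r=(\alpha_{e,p}\alpha_{e,q})^{|J_e|}$ over
$\C[\xi_j,\xi_j'][[\xi_k]]$. The norm of $s$ has weight $rm\delta_e$, so its
exponents, divided by $rm$, are non-negative states. By Dickson's lemma only
finitely many of them are minimal; let $\Pi$ be the convex hull of these.

The map $(f_p,f_q):\C^2\to\C^2$ is \'etale over $(0,1)$ and $(1,0)$. So on the
slice belonging to $\theta$, the norm is a product of $r$ Taylor series of $s$.
Up to rescaling by roots of unity these are the series at the corners of type
$\theta$, each taken equally often. Newton polyhedra add under multiplication,
and $y\mapsto y_\theta$ is injective on states. Hence
$\{y_\theta:y\in\Pi\}+\R^n_+$ is $1/m$ times the average over the corners of
type $\theta$ on this copy. Averaging $\Pi$ over the copies gives
\eqref{eq:Pi}.

For the $p$-corners, $\Omega_\theta$ is an average over the nodes of type $p$.
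It is therefore the same for all edges at $p$, and we denote it by $\Omega_p$.
By \eqref{eq:Pi}, for every edge $e$ at $p$, a minimal point of $\Omega_p$ is
of the form $y_p$ with $y$ minimal in $\Pi_e$.

\begin{claim}
If $y$ is minimal in $\Pi_e$ and $q$ is an end of $e$, then $y_q=x+v$, where
$x$ is minimal in $\Omega_q$, and $v\geq0$ is light for all edges at $q$ other
than $e$.
\end{claim}

Indeed, write $y_q=x+v$ with $x$ minimal and $v\geq0$, and let $x=\hat y_q$
with $\hat y\in\Pi_e$. If $v$ were non-zero and light for $e$, then
Lemma~\ref{lem:growth} for the degree $0$ would give $y-\hat y\geq0$, contrary
to the minimality of $y$. So $v$ is zero or not light for $e$, and the claim
follows.

Let $y$ be minimal in $\Pi_e$. We show by induction that at every vertex of the
tree its orbit has the form $x+v$, with $x$ minimal in the relevant $\Omega_q$
and $v\geq0$ light for the edges leading away from the root. The claim starts
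the induction. When we cross a further edge $e'$, the transport of $x$ is again
of this form, by the claim applied to $\Pi_{e'}$. The transport of $v$, for the
degree $0$, is non-negative and light for the subsequent edges by
Lemma~\ref{lem:growth}. Adding the two completes the induction.

Thus $y$ is admissible. Every point of $\Pi_e$ dominates a minimal one, so the
lemma follows from \eqref{eq:Pi}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:formula}]
By Lemma~\ref{lem:upper} it is enough to prove that
$\ord_Fs\geq m\inf_{\Delta_e}F$. For $\omega\in\R_+^n$ put
$h_\theta(\omega)=\inf_{y\in\Delta_e}\langle\omega,y_\theta\rangle$.

Suppose first that $\omega\in\Z_{>0}^n$. At each corner, the $\omega$-weighted
order is a multiple of a divisorial valuation of $X$. By Lemma~\ref{lem:lower},
the average of the weighted orders of $s$ over the corners of type $\theta$ is
at least $mh_\theta(\omega)$. We claim that each of these orders is at least
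$mh_\theta(\omega)$. By Lemma~\ref{lem:upper}, a general global section of
$lmD$ has weighted order at most $lmh_\theta(\omega)+o(l)$ at each of these
corners. If the claim failed at one corner, a general linear combination of
such a section with $s^l$ would violate the bound on the average for large $l$.
The claim extends to all $\omega\in\Z^n_{\geq0}$ by approximation from above.

Now let $F$ be arbitrary. Choose a corner, of type $\theta$ say, which lies on
every component of the divisors $\xi_j=0$ and $\xi'_j=0$ containing the centre
of $F$. Let $\omega$ list the orders along $F$ of the $\xi$'s which vanish at
this corner, so that $F(y)=\langle\omega,y_\theta\rangle$. Then $\ord_Fs$ is at
least the $\omega$-weighted order of $s$ along the intersection of $Z_e$ with
these components. This weighted order can be computed at the corner, so it is
at least $mh_\theta(\omega)=m\inf_{\Delta_e}F$.
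\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
Take $X,\pi,D_0,D_1$ as in Lemma~\ref{lem:algebraic}.

\medskip\noindent
{\bf Case 1: $\delta$ is transient.}
Let $x\in\Delta_p$ and $R>\max(C_\delta,|x|)$. Suppose that across some edge
the norm of a non-negative vector increases to a value greater than $C_\delta$,
the new vector being non-negative too. By Lemma~\ref{lem:growth}, applied
backwards, the new vector is not light for that edge. So the orbit is
non-negative and increasing in norm everywhere beyond it.

It follows that the vertices at which the orbit of $x$ has norm at most $R$
form a subtree. This subtree contains no ray, so it is finite by K\"onig's
lemma, and $x$ is escaping. For vectors close to $x$, the norm still increases
to a value greater than $R$ across each edge leaving the subtree. Such a vector
is therefore admissible as soon as its orbit is non-negative on the subtree and
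at the adjacent vertices. Hence $\Delta_e$ is defined near each of its points
by finitely many rational inequalities. The compact convex set
\[
K_e=\{y\in\Delta_e:|i|\leq n\rho\}
\]
is thus a rational polytope, possibly empty.

Choose $m$ so large and divisible that \eqref{eq:serre} holds, and that the
first assertion of Lemma~\ref{lem:upper} holds for all vertices of all the
$K_e$. Let $F$ be centred in $Z$. Among the components containing its centre,
choose one, $S$, for which $\ord_FI_S$ is largest; say $S$ is a copy of $Z_e$.
At most $n$ components pass through any point, so $\ord_FI\leq n\ord_FI_S$. For
$y\in K_e$ we have $mF(y)\geq\ord_F\bb_m$ by the choice of $m$. For
$y\in\Delta_e\setminus K_e$ we have
\[
mF(y)\geq mn\rho\ord_FI_S\geq m\rho\ord_FI\geq\ord_F\bb_m\ .
\]
By Proposition~\ref{prop:formula}, $\ord_F\bb_m=m\sigma_F(D)$. Outside $Z$ the
ideal $\bb_m$ is trivial.

Let $\mu:Y\to X$ be a log resolution of $\bb_m$, and write $\mu^*D=P+N$, with
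$mP$ free and $mN$ the fixed part. By Proposition~\ref{prop:formula} again,
every section of $lmD$ near $Z$ vanishes along $lmN$. So this is a Zariski
decomposition, and the $m$-th Veronese subalgebras of our two algebras are
those of the free divisor $mP$. These are finitely generated. As the algebras
themselves are graded domains, they are finitely generated too.

\medskip\noindent
{\bf Case 2: $\delta$ is wild.}
Let $p,x_i,\gamma_i$ be as in the definition. We show that the closed convex
set $\Omega=\Delta_p+\R^n_+$ is not a polyhedron.

Each $x_i$ is minimal in $\Delta_p$. Indeed, a non-zero $v\geq0$ is light for
one of the two edges of $\gamma_i$ at the root. In that direction the orbit of
$v$ for the degree $0$ is non-negative and tends to infinity, while the orbit
of $x_i$ is bounded. So $x_i-v$ is not admissible.

Suppose that $x_i$ and $x_j$, with $i\neq j$, lie in the relative interior of
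the same face of $\Omega$. Then $x_i=tx_j+(1-t)(x+v)$ for some $0<t<1$,
$x\in\Delta_p$ and $v\geq0$. Minimality of $x_i$ forces $v=0$. Since transport
is affine and the orbit of $x$ is non-negative, the orbit of $x_j$ is at most
$1/t$ times that of $x_i$. It is thus bounded along $\gamma_i$, a
contradiction. So $\Omega$ has infinitely many faces.

By Proposition~\ref{prop:formula}, the support function
$h(\omega)=\inf_{x\in\Omega}\langle\omega,x\rangle$ gives, for
$\omega\in\Z^n_{>0}$, the asymptotic order of $D$ along the $\omega$-weighted
valuation at a node of type $p$. Assume that $\mu^*D=P+N$ is a real Zariski
decomposition. Every Cartier divisor on $Y$ is a difference of two $\mu$-free
ones, and each of these is defined by a fractional ideal on $X$. So by
\eqref{eq:sigmaN}, $h$ is a real linear combination of the support functions of
the Newton polyhedra of finitely many ideals. Then $h$ is piecewise linear with
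finitely many pieces, and $\Omega$ is a polyhedron, which is false.

Finally, assume that one of the two algebras is finitely generated. Then some
Veronese subalgebra, say the $m$-th, is generated in degree one. By
Proposition~\ref{prop:formula}, $mh$ is the support function of the Newton
polyhedron of the absolute, respectively relative, base ideal of $mD$. This is
again impossible, and the proof is complete.
\end{proof}

\end{document}
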